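\documentclass[12pt]{article}
\usepackage{amssymb, amsthm}
\usepackage{amsmath}

\newtheorem{Rem}{Remark}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tn}{|\!|\!|}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Aleksandrov--Krylov maximum principle\\
in mixed norms for non-divergence parabolic\\
equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1976 N.V. Krylov \cite{Kr76} found a parabolic version of the Aleksandrov maximum principle. It concerns the operator
\begin{equation}\label{L}
{\cal L}u=\partial_tu-a^{ij}(x,t)D_iD_ju,\qquad x\in\R^n,\quad n\ge1,
\end{equation}
with measurable coefficients $a^{ij}=a^{ji}$ such that
\begin{equation}\label{ell}
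\nu|\xi|^2\le a^{ij}\xi_i\xi_j\le\nu^{-1}|\xi|^2,\qquad \xi\in\R^n,\quad 0<\nu<1.
\end{equation}
In a bounded cylinder $Q$ with parabolic boundary $\partial'Q$ one has
\begin{equation}\label{AK}
\sup_Qu\le\sup_{\partial'Q}u+C\,\|({\cal L}u)_+\|_{X(Q)},
\end{equation}
where $X=L_{n+1}$ and $C$ does not depend on the smoothness of the coefficients. This estimate underlies the Krylov--Safonov theory \cite{KS} and its applications to nonlinear equations.

For parabolic problems it is natural to allow different exponents in $x$ and in $t$. This gives two scales of spaces, $L_{p,q}$ and $\widetilde L_{p,q}$, with the norms
$$
\|f\|_{p,q}=\Big(\int\Big(\int|f|^pdx\Big)^{q/p}dt\Big)^{1/q},\qquad
\tn f\tn_{p,q}=\Big(\int\Big(\int|f|^qdt\Big)^{p/q}dx\Big)^{1/p}.
$$
In 1987 A.I. Nazarov (see \cite{Na}) proved (\ref{AK}) for $n/p+1/q\le1$, with $X=L_{p,q}$ if $p\ge q$ and with $X=\widetilde L_{p,q}$ if $p\le q$. By Minkowski's inequality, this is in each case the stronger of the two norms.

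V. Kozlov and A. Nazarov \cite{KN} obtained coercive estimates for the Dirichlet problem in both scales and for all $1<p,q<\infty$, when the coefficients are measurable in $t$ and continuous in $x$. Their theorem on quasilinear equations, however, covers only the stronger norm. They pointed out the reason: it was unknown whether (\ref{AK}) holds for the weaker one. The stronger norm is also used in Krylov's theory of It\^o equations with measurable diffusion and singular drift \cite{Kr21}, \cite{Kr26}. To our knowledge, the question has remained open.

We answer it for all exponents. Let $X$ be $L_{p,q}$ or $\widetilde L_{p,q}$, $1<p,q<\infty$, and let $r$ be the exponent of the inner integral, that is, $r=p$ for $L_{p,q}$ and $r=q$ for $\widetilde L_{p,q}$. Theorem \ref{main} states that {\em estimate {\rm(\ref{AK})} holds for every $\nu$ if and only if}
\begin{equation}\label{crit}
\frac np+\frac1q\le1\qquad\mbox{and}\qquad r\ge n+1 .
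\end{equation}
So for the weaker norm the maximum principle is true only when it follows from the case $X=L_{n+1}$ by H\"older's inequality.

The same condition (\ref{crit}) is necessary and sufficient for two other properties. One is uniqueness for the Dirichlet problem among continuous functions with $\partial_tu,D^2u\in X$. The other is the coercive estimate
\begin{equation}\label{coer}
\|\partial_tu\|_X+\|D^2u\|_X\le C\,\|\partial_tu-H(D^2u)\|_X
\end{equation}
for all convex uniformly elliptic $H$. H. Dong and N.V. Krylov \cite{DKr} proved such estimates for $p,q>n+1$. Condition (\ref{crit}) allows the outer exponent to be much smaller; for instance, any $q>1$ is admissible in $L_{p,q}$ if $p$ is large.

The negative results are obtained in a stronger form. For a Borel function on $\R^{n+1}$, $r\ge1$ and $\sigma>0$ we put
\begin{equation}\label{seg}
[f]_{r,\sigma}=\sup_\ell\,|\ell|^\sigma\Big(\frac1{|\ell|}\int_\ell|f|^r\Big)^{1/r},
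\end{equation}
where $\ell$ runs over {\em all} straight segments in $\R^{n+1}$ of length $|\ell|\le1$. On bounded sets this norm dominates every mixed norm with inner exponent $r$. Assume that
\begin{equation}\label{rnu}
1\le r<\frac{n+1}{1+n\nu}.
\end{equation}
Any $r<n+1$ is allowed here for small $\nu$, and some $r>1$ is allowed for every $\nu<1$. For arbitrary $\sigma>0$ we prove the following.

\begin{itemize}
\item An equation ${\cal L}u=0$ can have a nonzero compactly supported solution with $[\partial_tu]_{r,\sigma}+[D^2u]_{r,\sigma}<\infty$ (Theorem \ref{compact}).

\item The H\"older estimate and the Harnack inequality fail for ${\cal L}u+b^iD_iu=0$, even if $[b]_{r,\sigma}$ is arbitrarily small (Corollary \ref{harnack}).

\item An It\^o equation with bounded uniformly nondegenerate diffusion and such a drift may have no weak solution (Theorem \ref{sde}).
\end{itemize}

In particular, {\em the Krylov--Safonov theorem is false for drifts with small $\sup_t\|b(\cdot,t)\|_{L_p}$, $n<p<n+1$}. These drifts are subcritical: they satisfy the Ladyzhenskaya--Prodi--Serrin condition $n/p+2/q<1$. Under this condition the Harnack inequality holds for equations in divergence form \cite{AS}, and for unit diffusion and $n\ge2$ the It\^o equation has a unique strong solution \cite{KR}. For $r=1$ our examples have uniformly continuous leading coefficients and a drift in the parabolic Kato class.

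The closest earlier results concern $n=1$ and $p=q$. Krylov \cite{Kr16} gave counterexamples for $p<3/2$. Recently H. Dong and Z. Li \cite{DL} disproved (\ref{AK}) for $p\le2/(1+\nu)$, which is the number in (\ref{rnu}) for $n=1$. Like them, we use the staircase laminates introduced by D. Faraco \cite{F} (see also \cite{CFM}, \cite{AFS}), splitting $\partial_tu$ and the second derivatives in turn. We realize the splittings by oscillations with smooth amplitudes, in the manner of J. Nash \cite{Nash}.

What makes the order of integration matter is the choice of phases. We replace $\lambda t$ and $\lambda x_j$ by
$$
\lambda t+\lambda^{1/3}(|x|^2+t^2)\qquad\mbox{and}\qquad \lambda x_j+\lambda^{1/3}(|x|^2+t^2).
$$
The added term is too small to affect $\partial_tu$ and $D^2u$ as $\lambda\to\infty$. Yet it makes each oscillation equidistributed along every straight line. The concentration produced in all $n+1$ variables is then already seen by the inner integral, and the outer exponent plays no role.

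Sect.~\ref{pos} contains the positive results and Sect.~\ref{osc} the basic construction. The criterion (\ref{crit}) is proved in Sect.~\ref{dir}, and equations with drift are treated in Sect.~\ref{drift}. Two properties of the norms are verified in the Appendix.

\medskip

Our notation is as follows. A point of $\R^{n+1}$ is $z=(x,t)$, with coordinates $z_0=t$ and $z_j=x_j$, $1\le j\le n$. The symbols $Du$ and $D^2u$ refer to derivatives in $x$, and repeated indices are summed in (\ref{L}) and similar expressions. We put
$$
Q_R(z^0)=\{z:\ |x-x^0|<R,\ |t-t^0|<R^2\},\qquad Q_R=Q_R(0),\qquad Q=Q_1 .
$$
The set of symmetric matrices satisfying (\ref{ell}) is $\mathbb S_\nu$, and ${\cal P}(M)=\max_{A\in\mathbb S_\nu}\tr(AM)$. Every number between $-{\cal P}(-M)$ and ${\cal P}(M)$ equals $\tr(AM)$ for some $A\in\mathbb S_\nu$. By the spectral theorem, $A$ can be chosen as a Borel function of $M$ and of this number. We write
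$$
Ju=(-\partial_tu,\,D^2u).
$$
Positive constants are denoted by $C$.

\section{The estimates for admissible exponents}\label{pos}

In this section $X=X_{p,q}$ is one of the spaces $L_{p,q}$, $\widetilde L_{p,q}$, where $1<p,q<\infty$ and (\ref{crit}) holds. By $X_{\bar p,\bar q}$ we mean the space of the same scale with other exponents.

The next statement is the dual form of (\ref{AK}) for $X=L_{\infty,1}$ and $X=\widetilde L_{n,\infty}$, see \cite[Lemmas 2.4 and 2.2]{Na}, and for $X=L_{p_0}$, see \cite{E}, \cite{CFKS}.

\begin{prop}\label{green}
There is $p_0=p_0(n,\nu)\in(1,n+1)$ with the following property. Let the coefficients of $\cal L$ be smooth in $\overline Q$, let $\Gamma^{\cal D}$ be the Green function of the Dirichlet problem in $Q$, and let $G=\Gamma^{\cal D}(z^0,\cdot)$, $z^0\in Q$. Then
$$
\|G\|_{1,\infty}+\tn G\tn_{n',1}+\|G\|_{p_0',p_0'}\le C(n,\nu),
$$
where a prime denotes the conjugate exponent.
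\end{prop}

The interpolation argument of \cite{Na} now gives (\ref{AK}) with some room in the exponents.

\begin{lem}\label{AKlem}
There exist $\bar p,\bar q\ge1$ such that
\begin{equation}\label{bar}
\begin{array}{lll}
\bar p<p,&\ \bar q<\min\{p,q\}&\quad\mbox{if }\ X=L_{p,q},\\
\bar q<q,&\ \bar p<\min\{p,q\}&\quad\mbox{if }\ X=\widetilde L_{p,q},
\end{array}
\end{equation}
and {\rm(\ref{AK})} holds with the norm of $X_{\bar p,\bar q}$ and $C=C(n,\nu,p,q)$ for all $u\in C(\overline Q)$ such that $Ju$ belongs locally to $X_{\bar p,\bar q}$.
\end{lem}

\begin{proof}
Put $\theta=(n+1)/r\in(0,1]$. If $X=L_{p,q}$, we set
$$
\frac1{\bar p}=\frac\theta{p_0}>\frac1p,\qquad
\frac1{\bar q}=\frac\theta{p_0}+1-\theta>1-\frac np\ge\max\Big\{\frac1p,\frac1q\Big\}.
$$
If $X=\widetilde L_{p,q}$, we set
$$
\frac1{\bar q}=\frac\theta{p_0}>\frac1q,\qquad
\frac1{\bar p}=\frac\theta{p_0}+\frac{1-\theta}n>\frac1n\Big(1-\frac1q\Big)\ge\max\Big\{\frac1p,\frac1q\Big\}.
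$$
By Proposition \ref{green} and H\"older's inequality, $G$ is bounded in $X_{\bar p',\bar q'}$. This proves (\ref{AK}) for smooth $u$ and smooth coefficients. In the general case we work in $Q_R$, $R<1$, and mollify the coefficients and the function $u$. Since $\bar p$ and $\bar q$ are finite, we can pass to the limit. Then we let $R\to1$.
\end{proof}

We turn to estimate (\ref{coer}). We call a function $H$ on symmetric matrices {\em $\nu$-elliptic} if $H(0)=0$ and $H(M)-H(M')\le{\cal P}(M-M')$ for all $M,M'$. We recall two facts. The first is the Evans--Krylov theory, and the second is the parabolic $W^{2,\eps}$ estimate; see \cite{W}, and for (ii) also \cite{Da}.

\begin{prop}\label{known}
There are $\alpha,\gamma\in(0,1)$ and $C$, depending only on $n$ and $\nu$, with the following properties.

{\rm(i)} Let $H$ be convex and $\nu$-elliptic. For Lipschitz $f$ and continuous data on $\partial'Q$, the equation $\partial_tv-H(D^2v)=f$ has a unique solution $v\in C(\overline Q)\cap C^{2,1}(Q)$. If $f=0$, then the parabolic $C^\alpha(Q_{1/2})$ norm of $D^2v$ is at most $C\sup_Q|v|$.

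{\rm(ii)} Let $v\in C^{2,1}(Q)$ and ${\cal L}v\ge0$. Then for every $\lambda>0$ the inequalities $D^2v\ge-\lambda I$ and $\partial_tv\le\lambda$ hold in $Q_{1/2}$ outside a set of measure at most $C(\sup_Q|v|/\lambda)^{2\gamma}$.
\end{prop}

Together with ${\cal L}v\ge0$, the two inequalities in (ii) give $|D^2v|\le C\lambda$. Hence
\begin{equation}\label{lin}
\int_{Q_{1/2}}|D^2v|^\gamma\,dz\le C\sup_Q|v|^\gamma\qquad\mbox{if }\ {\cal L}v\ge0 .
\end{equation}

For $f\in C_0^\infty(\R^{n+1})$ and convex $\nu$-elliptic $H$, the equation
\begin{equation}\label{bell}
\partial_tu-H(D^2u)=f\qquad\mbox{in }\ \R^{n+1}
\end{equation}
has a unique bounded classical solution that vanishes for large negative $t$. Estimate (\ref{coer}) will always refer to these solutions. The proof below follows the sharp function method of \cite{DKr}, with a mixed-norm maximal function in place of the usual one.

\begin{thm}\label{bellman}
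Let {\rm(\ref{crit})} hold and let $H$ be convex and $\nu$-elliptic. Then the solution of {\rm(\ref{bell})} satisfies {\rm(\ref{coer})} with $C=C(n,\nu,p,q)$.
\end{thm}

\begin{proof}
Take $\bar p,\bar q$ from Lemma \ref{AKlem}. For a cylinder $Q'=Q_R(z^0)$ put
$$
\{g\}_{Q'}=\frac{\|g\|_{X_{\bar p,\bar q}(Q')}}{\|1\|_{X_{\bar p,\bar q}(Q')}},\qquad
{\cal M}g(z)=\sup_{Q'\ni z}\{g\}_{Q'} .
$$

Step 1. {\em The operator $\cal M$ is bounded in $X$}. Let $M_x$ and $M_t$ be the Hardy--Littlewood maximal operators in $x$ and in $t$. If $X=L_{p,q}$, then
$$
{\cal M}g\le\Big(M_t\big((M_x|g|^{\bar p})^{\bar q/\bar p}\big)\Big)^{1/\bar q}.
$$
By (\ref{bar}), $M_x$ is bounded in $L_{p/\bar p}(\R^n)$. Also by (\ref{bar}) and the vector-valued maximal theorem \cite{FS}, $M_t$ is bounded in $L_{p/\bar q,\,q/\bar q}$. For $X=\widetilde L_{p,q}$ the roles of $x$ and $t$ are interchanged.

\medskip
Step 2. {\em A local estimate}. Let $v$ solve $\partial_tv=H(D^2v)$ in $Q$ with $v=u$ on $\partial'Q$. The function $w=u-v$ satisfies ${\cal L}w=f$ for some operator (\ref{L}). Let $\psi$ solve $\partial_t\psi-{\cal P}(D^2\psi)=|f|$ in $Q$ with $\psi=0$ on $\partial'Q$. This equation also has the form (\ref{L}), so Lemma \ref{AKlem} gives $|w|+|\psi|\le C\{f\}_Q$. Since ${\cal L}\psi\ge|f|$, inequality (\ref{lin}) applies to $\psi$ and to $\psi+w$. Therefore
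\begin{equation}\label{w}
\int_{Q_{1/2}}|D^2w|^\gamma\,dz\le C\{f\}_Q^\gamma .
\end{equation}

By the Poincar\'e inequality there is an affine function $l(x)$ such that $\|u-l\|_{L_1(Q_2)}\le C\|Ju\|_{L_1(Q_2)}$. In $Q_2$ we write $u-l$ as the sum of a caloric function and a function vanishing on $\partial'Q_2$. The second summand is estimated by Lemma \ref{AKlem}, and the first by the interior estimate for the heat equation. This gives $\sup_Q|u-l|\le C\{Ju\}_{Q_2}$. By the maximum principle the same bound holds for $v-l$, which solves the same equation as $v$. Proposition \ref{known}(i) and (\ref{w}) now imply, for $0<\rho<1/2$,
\begin{equation}\label{meanosc}
\frac1{|Q_\rho|}\int_{Q_\rho}|D^2u-D^2v(0)|^\gamma dz\le C\rho^{-n-2}\{f\}_Q^\gamma+C\rho^{\alpha\gamma}\{Ju\}_{Q_2}^\gamma .
\end{equation}

Step 3. {\em The global estimate}. Since $u$ is bounded, Proposition \ref{known}(i) and scaling give $|D^2u|\le C_u(1+|x|^2+|t|)^{-1}$. We have $n/p+2/q<2$, so $D^2u\in X$.

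Let $g^\#$ be the sharp function of $g$ with respect to the cylinders $Q_R(z^0)$. By translation and scaling, (\ref{meanosc}) yields
$$
\big(|D^2u|^\gamma\big)^\#\le C\rho^{-n-2}({\cal M}f)^\gamma+C\rho^{\alpha\gamma}({\cal M}Ju)^\gamma .
$$
The Fefferman--Stein inequality $\|g\|\le C\|g^\#\|$ holds for all $g$ in a mixed-norm space of either scale with exponents in $(1,\infty)$, see \cite[Sect.~2]{DK}. We apply it in $X_{p/\gamma,\,q/\gamma}$. Using Step 1 and the inequality $|Ju|\le C(|D^2u|+|f|)$, we obtain
$$
\|D^2u\|_X\le C_\rho\|f\|_X+C\rho^\alpha\|D^2u\|_X .
$$
It remains to fix a small $\rho$ and to express $\partial_tu$ from (\ref{bell}).
\end{proof}

\section{Rapidly oscillating perturbations}\label{osc}

In this section $\|\cdot\|$ is one of three norms on $\R^{n+1}$. To each we attach phases $\varphi_{j,\lambda}$ and finite exponents $r_j\ge1$, $0\le j\le n$:
$$
\begin{array}{lll}
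\|\cdot\|_{p,q}\ \mbox{ or }\ \tn\cdot\tn_{p,q}:&\ \varphi_{j,\lambda}=\lambda z_j,&\ r_0=q,\ \ r_1=\dots=r_n=p;\\[3pt]
[\,\cdot\,]_{r,\sigma}:&\ \varphi_{j,\lambda}=\lambda z_j+\lambda^{1/3}|z|^2,&\ r_0=\dots=r_n=r.
\end{array}
$$
We assume that
\begin{equation}\label{kappa}
\varkappa:=\sum_{j=0}^n\frac1{r_j}>1+n\nu .
\end{equation}
The norms are monotone with respect to $|f|$, and they are finite for bounded Borel functions with compact support. They have two further properties, proved in Lemma \ref{app}. Below, periodic means $1$-periodic.

\medskip
(A) {\em If $P$ is continuous with compact support and $h$ is continuous and periodic, then}
$$
\limsup_{\lambda\to\infty}\|P\,h(\varphi_{j,\lambda})\|\le\|P\|\,\|h\|_{L_{r_j}(0,1)} .
$$

(B) {\em If $\Sigma$ is a finite union of spheres in $\R^{n+1}$, then there are continuous functions $\tau$ with compact support and arbitrarily small norm such that $0\le\tau\le1$ and $\tau=1$ near $\Sigma$.}
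\medskip

The values of $Ju$ lie in the Euclidean space of pairs $m=(m_0,M)$, where $m_0\in\R$ and $M$ is a symmetric matrix. We put $A\cdot m=m_0+\tr(AM)$, so that ${\cal L}u=-A\cdot Ju$ for $A=(a^{ij})$. The set
$$
{\cal K}=\Big\{m:\ \min_{A\in\mathbb S_\nu}A\cdot m<0<\max_{A\in\mathbb S_\nu}A\cdot m\Big\}
$$
is open and invariant under multiplication by nonzero real numbers. Where $Ju\in{\cal K}$, the equation ${\cal L}u=0$ can be satisfied by a choice of coefficients. Finally, let $E_0=(1,0)$ and $E_j=(0,e_j\otimes e_j)$, $1\le j\le n$.

The first lemma describes the staircase. At step $k$ the point $m^{k-1}$ is split into a point $\widehat m^k\in{\cal K}$ and the next point $m^k$, which carries the weight $\beta_k$.

\begin{lem}\label{stairs}
There exist $\rho\in(0,1)$, indices $j_k\in\{0,\dots,n\}$ and numbers $s_k,d_k>0$, $k\ge1$, with the following properties. Put $m^0=E_0$ and
$$
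m^k=m^{k-1}+s_kE_{j_k},\qquad \widehat m^k=m^{k-1}-d_kE_{j_k},
$$
$$
\beta_k=\frac{d_k}{s_k+d_k},\qquad \pi_0=1,\qquad \pi_k=\pi_{k-1}\,\beta_k^{1/r_{j_k}} .
$$
Then the closed ball of radius $\rho$ about each $\widehat m^k$ lies in $\cal K$, and
\begin{equation}\label{sum}
\sum_{k\ge1}(s_k+d_k)\,\pi_{k-1}<\infty,\qquad \lim_{k\to\infty}(1+|m^k|)\,\pi_k=0 .
\end{equation}
\end{lem}

\begin{proof}
For $1\le k\le n$ we take $j_k=k$, $s_k=1$ and $d_k=k$. Then $I\cdot\widehat m^k=0$. A small change of the $k$-th diagonal entry of $I$ gives this expression either sign, so $\widehat m^k\in{\cal K}$. After these steps we reach the point $E=E_0+\dots+E_n$.

By (\ref{kappa}) we can fix $\delta$ with $n\nu<\delta<\min\{n,\varkappa-1\}$. Each point $m=E-(1+\delta)E_j$ belongs to $\cal K$. Indeed, $I\cdot m=n-\delta>0$. If $j=0$, then $(\nu I)\cdot m=n\nu-\delta<0$. If $j\ge1$, then the diagonal matrix $A$ with $j$-th entry $\nu^{-1}$ and other entries $\nu$ gives
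$$
A\cdot m=1+(n-1)\nu-\delta/\nu<1+(n-1)\nu-n\le0 .
$$
Next we fix $\eta>0$ so small that
\begin{equation}\label{points}
E+\eta\sum_{i<j}E_i-(1+\delta)E_j\in{\cal K},\qquad 0\le j\le n,
\end{equation}
and
$$
\vartheta:=(1+\eta)\Big(\frac{1+\delta}{1+\delta+\eta}\Big)^{\varkappa}<1 .
$$
The latter is possible because $\log\vartheta=\eta\big(1-\frac{\varkappa}{1+\delta}\big)+O(\eta^2)$.

The remaining steps form cycles of length $n+1$, numbered by $l=0,1,\dots$. In cycle $l$ the index $j_k$ runs through $0,\dots,n$, and
$$
s_k=\eta(1+\eta)^l,\qquad d_k=(1+\delta)(1+\eta)^l .
$$
This cycle leads from $(1+\eta)^lE$ to $(1+\eta)^{l+1}E$, and its points $\widehat m^k$ are the points (\ref{points}) multiplied by $(1+\eta)^l\ge1$. So one radius $\rho$ serves for all $k$. In every cycle $\beta_k=(1+\delta)/(1+\delta+\eta)$. Hence the terms in (\ref{sum}) that belong to cycle $l$ do not exceed $C\vartheta^l$.
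\end{proof}

\begin{lem}\label{wave}
Let $P\in C_0^\infty(\R^{n+1})$, let $g$ be a smooth periodic function with zero mean, and let $0\le j\le n$. For every $\lambda\ge1$ there is a smooth function $w$ such that $\supp w\subset\supp P$ and
$$
|w|+|Dw|+\big|Jw-P\,g(\varphi_{j,\lambda})E_j\big|\le C\lambda^{-1/3},
$$
where $C$ depends on $P$ and $g$ but not on $\lambda$.
\end{lem}

\begin{proof}
Write $\varphi=\varphi_{j,\lambda}$. On $\supp P$, all derivatives of $\varphi-\lambda z_j$ are $O(\lambda^{1/3})$.

If $j\ge1$, take a periodic $G$ with $G''=g$ and put $w=\lambda^{-2}PG(\varphi)$. Then $w$, $Dw$ and $\partial_tw$ are $O(\lambda^{-1})$, and $D^2w=Pg(\varphi)\,e_j\otimes e_j+O(\lambda^{-2/3})$.

If $j=0$, take a periodic $G$ with $G'=g$ and put $w=-\lambda^{-1}PG(\varphi)$. Then $-\partial_tw=Pg(\varphi)+O(\lambda^{-2/3})$. Each differentiation in $x$ costs at most a factor $\lambda^{1/3}$, so $w$, $Dw$ and $D^2w$ are $O(\lambda^{-1/3})$.
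\end{proof}

Let $u$ be smooth near a set $K$. We call a continuous function $F\ge0$ a {\em majorant of $u$ on $K$} if
$$
Ju(z)\in{\cal K}\quad\mbox{or}\quad|Ju(z)|<F(z)\qquad\mbox{for every }z\in K .
$$
A small majorant makes $u$ an approximate solution.

\begin{lem}\label{coef}
Let $U$ be open, $u\in C^\infty(U)$, and let $F$ be a majorant of $u$ on $U$. Then there is a smooth $A:U\to\mathbb S_\nu$ such that $|A\cdot Ju|\le(n+1)F$.
\end{lem}

\begin{proof}
Let $z\in U$. If $Ju(z)\notin{\cal K}$, we take $A=I$ near $z$. If $Ju(z)\in{\cal K}$, there are constant matrices $A^\pm\in\mathbb S_\nu$ with $\pm A^\pm\cdot Ju>0$ near $z$. A convex combination of them with smooth weights satisfies $A\cdot Ju=0$ there. The conditions on $A$ are convex, so these local choices can be glued by a partition of unity.
\end{proof}

The next lemma is the main step. It makes the majorant as small as we please, at a cost controlled by the previous majorant.

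\begin{lem}\label{step}
Let $U$ be open, $K\subset U$ compact and $u\in C^\infty(U)$. Let $F$ be a compactly supported majorant of $u$ on $K$, and let $\eps>0$. Then there is $w\in C_0^\infty(U)$ such that
$$
|w|+|Dw|\le\eps,\qquad\|Jw\|\le C\|F\|,
$$
and $u+w$ has a majorant $F'$ on $K\cup\supp w$ with compact support in $U$ and with $\|F'\|\le\eps$. Here $C$ depends only on $n$, $\nu$ and $r_0,\dots,r_n$.
\end{lem}

\begin{proof}
Step 1. {\em The amplitude}. The compact set $\{z\in K:Ju(z)\notin{\cal K}\}$ lies in the open set $U'=\{z\in U:|Ju|<F\}$. If it is empty, we take $w=0$ and $F'=0$. Otherwise we cover it by finitely many open balls with closures in $U'$. Let $V$ be the union of these balls and $\Sigma$ the union of their boundaries. Choose $S\in C_0^\infty(U')$ such that
\begin{equation}\label{S}
0\le S\le2F/\rho\quad\mbox{everywhere},\qquad |Ju|<\rho S/2\quad\mbox{on }\overline V .
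\end{equation}
In particular, $\min_{\overline V}S>0$.

We shall use a large integer $N$ and a small $\theta>0$, to be fixed in Step 3. Take $\tau$ from (B) with $\|\tau\|<\theta$. Since $\partial V\subset\Sigma$, there is $\zeta\in C_0^\infty(V)$ such that $0\le\zeta\le1$ and $\zeta=1$ at all points of $\overline V$ where $\tau<1$.

\medskip
Step 2. {\em The oscillations}. Put $j_0=0$. We define periodic step functions with zero mean by
$$
g_0^*=\chi_{[0,1/2)}-\chi_{[1/2,1)},\qquad
g_k^*=s_k\chi_{[0,\beta_k)}-d_k\chi_{[\beta_k,1)},\quad1\le k\le N .
$$
Let $\tau_k$ be a continuous periodic function such that $0\le\tau_k\le1$, $\tau_k=1$ near the jumps of $g_k^*$, and $\|\tau_k\|_{L_{r_{j_k}}(0,1)}<\theta$. Let $g_k$ be a mollification of $g_k^*$ which equals $g_k^*$ wherever $\tau_k<1$. Put $h_0=g_0$. For $k\ge1$ let $h_k$ be a smooth periodic function with $0\le h_k\le\chi_{[0,\beta_k)}$ on $[0,1)$, and with $h_k=\chi_{[0,\beta_k)}$ wherever $\tau_k<1$.

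Given frequencies $\lambda_0,\dots,\lambda_N$, we set
$$
\phi_k=\varphi_{j_k,\lambda_k},\qquad P_0=\zeta S,\qquad P_{k+1}=P_k\,h_k(\phi_k).
$$
Let $w_k$ be the function of Lemma \ref{wave} for $P_k$, $g_k$, $j_k$ and $\lambda_k$, and put
$$
w=\sum_{k=0}^Nw_k\in C_0^\infty(V),\qquad W=\sum_{k=0}^NP_k\,g_k(\phi_k)E_{j_k}.
$$
The function $P_k$ depends only on $\lambda_0,\dots,\lambda_{k-1}$. By Lemma \ref{wave} and (A), we can therefore choose the frequencies one after another so large that
\begin{equation}\label{err}
|w|+|Dw|\le\eps,\qquad|Jw-W|\le\rho S/2,
\end{equation}
and
$$
\|S\tau_k(\phi_k)\|\le2\theta\|S\|\quad(k\ge0),\qquad
\|P_{k+1}\|\le2^{1/N}\beta_k^{1/r_{j_k}}\|P_k\|\quad(k\ge1).
$$
Since $|P_1|\le S$, it follows that $\|P_{k+1}\|\le2\pi_k\|S\|$ for $0\le k\le N$. By (\ref{sum}), (\ref{S}) and (\ref{err}),
$$
\|Jw\|\le\Big(2+2\sum_{k\ge1}(s_k+d_k)\pi_{k-1}\Big)\|S\|\le C\|F\| .
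$$

Step 3. {\em The new majorant}. On $K\setminus V$ we have $J(u+w)=Ju\in{\cal K}$. On $\overline V$, (\ref{S}) and (\ref{err}) give
\begin{equation}\label{near}
|J(u+w)-W|<\rho S .
\end{equation}
Consider a point of $\overline V$ at which $\tau<1$ and $\tau_k(\phi_k)<1$ for all $k$. There $P_1=\pm S$, and the first term of $W$ is $P_1m^0$. For $k\ge1$ the pair $(h_k(\phi_k),g_k(\phi_k))$ equals either $(1,s_k)$ or $(0,-d_k)$. Two cases are possible.

If some $h_k(\phi_k)$ vanishes, take the first such $k$. Then $W=\pm S\widehat m^k$, and $J(u+w)\in{\cal K}$ by (\ref{near}) and Lemma \ref{stairs}.

If none vanishes, then $W=\pm Sm^N$ and $|P_{N+1}|=S$. Hence $|J(u+w)|<(1+|m^N|)|P_{N+1}|$.

At all other points of $\overline V$ we use the rough bound $|J(u+w)|<C_NS$, where $C_N=2+\sum_{k=1}^N(s_k+d_k)$. Thus
$$
F'=(1+|m^N|)\,|P_{N+1}|+C_NS\Big(\tau+\sum_{k=0}^N\tau_k(\phi_k)\Big)
$$
is a majorant of $u+w$ on $K\cup\overline V$, and
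$$
\|F'\|\le2(1+|m^N|)\pi_N\|S\|+C_N\,\theta\,\big(\sup S+2(N+1)\|S\|\big).
$$
By (\ref{sum}), the right-hand side is less than $\eps$ if we first choose $N$ large and then $\theta$ small.
\end{proof}

\section{The maximum principle and the Dirichlet problem}\label{dir}

Iteration of Lemma \ref{step} produces exact solutions near any test function. For the norm (\ref{seg}), a bound on a weak derivative refers to a suitable Borel representative.

\begin{thm}\label{compact}
Let $\|\cdot\|$ be one of the norms of Sect.~{\rm\ref{osc}}, and let {\rm(\ref{kappa})} hold. For every $u_0\in C_0^\infty(Q)$ and $\eps>0$ there exist a function $u$ on $\R^{n+1}$, vanishing outside $Q$, and an operator {\rm(\ref{L})}, {\rm(\ref{ell})} such that $u$ and $Du$ are continuous and
$$
|u-u_0|+|Du-Du_0|\le\eps,\qquad\|\partial_tu\|+\|D^2u\|<\infty,\qquad{\cal L}u=0\ \mbox{ a.e.}
$$
Moreover, $u$ is the uniform limit of functions $u_k\in C_0^\infty(Q)$ such that $\|{\cal L}_ku_k\|\to0$ for some operators ${\cal L}_k$ with smooth coefficients satisfying {\rm(\ref{ell})}.
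\end{thm}

\begin{proof}
We may assume that $\eps\le1$. Let $K_0=\supp u_0$, and let $F_0$ be any compactly supported majorant of $u_0$ on $K_0$. We apply Lemma \ref{step} repeatedly with $U=Q$. This gives functions $u_k=u_{k-1}+w_k$, compact sets $K_k=K_{k-1}\cup\supp w_k\subset Q$ and majorants $F_k$ of $u_k$ on $K_k$ such that
$$
|w_k|+|Dw_k|\le2^{-k}\eps,\qquad\|F_k\|\le2^{-k},\qquad\|Jw_k\|\le C\|F_{k-1}\| .
$$
Since $u_k=0$ outside $K_k$, the function $F_k+2^{-k}$ is a majorant of $u_k$ on $\R^{n+1}$. Lemma \ref{coef} gives ${\cal L}_k$ with $|{\cal L}_ku_k|\le(n+1)(F_k+2^{-k})\chi_Q$, and so $\|{\cal L}_ku_k\|\to0$.

The functions $u_k$ and $Du_k$ converge uniformly to $u$ and $Du$. Each of our norms dominates the norm of $L_1(Q)$ up to a constant. Hence the series $Ju_0+\sum Jw_k$ converges to $Ju$ in $L_1$, and it converges absolutely almost everywhere. We represent $Ju$ by its sum at the points of absolute convergence and by zero elsewhere. By monotone convergence, $\|Ju\|\le\|Ju_0\|+\sum\|Jw_k\|<\infty$.

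For the same reason $F_k\to0$ almost everywhere in $Q$. Since $0\in\overline{\cal K}$, we have ${\rm dist}(Ju_k,{\cal K})\le F_k$. Therefore $Ju\in\overline{\cal K}$, and so
$$
-{\cal P}(-D^2u)\le\partial_tu\le{\cal P}(D^2u)\qquad\mbox{a.e.}
$$
Thus $\partial_tu=\tr(AD^2u)$ a.e. for a measurable $A$ with values in $\mathbb S_\nu$.
\end{proof}

For the norm $[\,\cdot\,]_{r,\sigma}$, condition (\ref{kappa}) is (\ref{rnu}). Integrating over segments parallel to the $x_1$-axis or to the $t$-axis, we find that
\begin{equation}\label{dom}
\|f\|_{r,q}+\tn f\tn_{p,r}\le C\,[f]_{r,\sigma},\qquad1\le p,q\le\infty,
\end{equation}
for functions $f$ vanishing outside $Q$. We can now prove the criterion.

\begin{thm}\label{main}
Let $X$ be $L_{p,q}$ or $\widetilde L_{p,q}$, $1<p,q<\infty$, and let $r$ be its inner exponent. The following statements are equivalent.

{\rm(i)} $n/p+1/q\le1$ and $r\ge n+1$.

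{\rm(ii)} For every $\nu$, estimate {\rm(\ref{AK})} holds with $C=C(n,\nu,p,q)$ for all operators {\rm(\ref{L})}, {\rm(\ref{ell})} and all $u\in C(\overline Q)$ with $\partial_tu,D^2u\in X(Q)$.

{\rm(iii)} For every $\nu$ and every such operator, the problem ${\cal L}u=0$ a.e. in $Q$, $u|_{\partial'Q}=0$ has only the zero solution in this class.

{\rm(iv)} For every $\nu$ and every convex $\nu$-elliptic $H$, solutions of {\rm(\ref{bell})} satisfy {\rm(\ref{coer})} with a constant independent of $f$.

\smallskip\noindent
More precisely, if
\begin{equation}\label{fail}
\max\Big\{\frac np+\frac1q,\ \frac{n+1}r\Big\}>1+n\nu,
\end{equation}
then the assertions of {\rm(ii)--(iv)} fail for this $\nu$. Estimate {\rm(\ref{AK})} then fails for smooth coefficients and $u\in C_0^\infty(Q)$, and estimate {\rm(\ref{coer})} fails for $H={\cal P}$.
\end{thm}

\begin{proof}
If (i) holds, then (ii) and (iii) follow from Lemma \ref{AKlem}, and (iv) is Theorem \ref{bellman}. If (i) fails, then (\ref{fail}) holds for small $\nu$. So it remains to prove the last assertion.

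If $n/p+1/q>1+n\nu$, we apply Theorem \ref{compact} with the norm of $X$. If $(n+1)/r>1+n\nu$, we apply it with the norm $[\,\cdot\,]_{r,1}$ and use (\ref{dom}). In both cases we take $\max u_0=2$ and $\eps=1$. Then $\max u\ge1$ and $Ju\in X$, which contradicts (iii). Since $u_k\to u$ uniformly and $\|{\cal L}_ku_k\|_X\to0$, the functions $u_k$ contradict (ii).

To disprove (iv), choose $f_k\in C_0^\infty(Q)$ with $f_k\ge|{\cal L}_ku_k|$ and $\|f_k\|_X\to0$. Let $v_k$ solve (\ref{bell}) with $H={\cal P}$ and $f=f_k$. We have
$$
\partial_tu_k-{\cal P}(D^2u_k)\le{\cal L}_ku_k\le f_k,
$$
so $v_k\ge u_k$ by the comparison principle. Since $v_k=0$ for $t\le-1$,
$$
\int_Q(u_k)_+\,dz\le2\int_Q|\partial_tv_k|\,dz\le C\|\partial_tv_k\|_X .
$$
The left-hand side has a positive limit, and therefore (\ref{coer}) cannot hold.
\end{proof}

\begin{Rem}\rm
By (\ref{dom}), the counterexample also covers infinite outer exponents. In particular, (\ref{AK}) fails in $L_{n,\infty}$ for small $\nu$, and in $\widetilde L_{\infty,1}$ for every $\nu<1$. These are the two endpoint spaces of \cite{Na} with the order of integration reversed.
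\end{Rem}

\begin{Rem}\rm
Take the norm $[\,\cdot\,]_{r,\sigma}$ with $\sigma<1$ in Theorem \ref{compact}. Integration of $D^2u_k$ along segments shows that $Du$ is H\"older continuous in $x$ with exponent $1-\sigma$. So uniqueness is not restored by $C^{1,\alpha}$ regularity in $x$ for any $\alpha<1$.
\end{Rem}

\section{Equations with singular drift}\label{drift}

In this section we assume (\ref{rnu}) and fix $\sigma\in(0,1)$ and $\eps>0$. Our drifts have the form $b\,e_1$, where the scalar function $b$ satisfies
\begin{equation}\label{b}
\big[e^{|z|}\,b\big]_{r,\sigma}\le\eps .
\end{equation}
As in (\ref{dom}), this implies that $\|b\|_{r,q}+\tn b\tn_{p,r}\le C\eps$ in the whole of $\R^{n+1}$, for all $1\le p,q\le\infty$.

For each $t$, the $L_r$-mean of $b(\cdot,t)$ over any ball of radius $R\le1$ is at most $C\eps R^{-\sigma}$. This is a subcritical Morrey condition. It gives, for $c>0$ and $\delta\le1$,
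$$
\sup_{x,t}\int_0^\delta\!\!\int_{\R^n}s^{-\frac{n+1}2}e^{-c|y|^2/s}\,|b(x+y,t\pm s)|\,dy\,ds\le C\eps\,\delta^{\frac{1-\sigma}2}.
$$
So $b$ also belongs to the parabolic Kato class. For equations in divergence form with H\"older continuous leading coefficients, drifts of this class preserve the Gaussian bounds \cite{Z}.

\subsection{The H\"older estimate and the Harnack inequality}

We show that any smooth function with $D_1u_0\ne0$ is close to a classical solution of an equation with such a drift.

\begin{thm}\label{smooth}
Let $U\subset\R^{n+1}$ be open, let $u_0\in C^\infty(U)$ satisfy $D_1u_0\ne0$ everywhere, and let $\omega$ be a positive continuous function on $U$. Then there exist smooth functions $u$ and $b$ on $U$ and a smooth $A=(a^{ij}):U\to\mathbb S_\nu$ such that
\begin{equation}\label{eqb}
\partial_tu-a^{ij}D_iD_ju+b\,D_1u=0\quad\mbox{in }U,
\end{equation}
$|u-u_0|+|Du-Du_0|\le\omega$, and $b$, extended by zero, satisfies {\rm(\ref{b})}.

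If $r=1$, then $A$ can be chosen so that its extension by the identity matrix is uniformly continuous on $\R^{n+1}$.
\end{thm}

\begin{proof}
We may assume that $\omega\le|D_1u_0|/2$. Choose compact sets $K_k$, $k\ge1$, covering $U$, and open sets $U_k$ with $K_k\subset U_k\Subset U$ that form a locally finite family in $U$. Put
$$
\eps_k=2^{-k}\inf_{U_k}\,\min\Big\{\omega,\ \frac{\eps\,e^{-|z|}|D_1u_0|}{2(n+1)}\Big\}>0 .
$$
We use the norm $[\,\cdot\,]_{r,\sigma}$. Define $u_k=u_{k-1}+w_k$ by applying Lemma \ref{step} to $u_{k-1}$, $U_k$, $K_k$ and $\eps_k$, with an arbitrary initial majorant. Let $F_k$ be the resulting majorant of $u_k$ on $K_k\cup\supp w_k$. The sums $u=u_0+\sum w_k$ and $F=\sum F_k$ are locally finite, and $|u-u_0|+|Du-Du_0|\le\omega$.

For $z\in U$, let $k=k(z)$ be the last index such that $z\in K_k\cup\supp w_k$. Then $Ju(z)=Ju_k(z)$. Hence $F$ is a majorant of $u$ on $U$. Take $A$ from Lemma \ref{coef} and put $b=-{\cal L}u/D_1u$. Then (\ref{eqb}) holds, and
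$$
e^{|z|}|b|\le\frac{2(n+1)e^{|z|}}{|D_1u_0|}\sum_kF_k\le\eps\sum_k2^{-k}\,\frac{F_k}{\eps_k} .
$$
This gives (\ref{b}).

If $r=1$, then (\ref{rnu}) holds for every ellipticity constant less than one. We then perform step $k$ with a constant $\nu_k\in[\nu,1)$, where $\nu_k\to1$. In the proof of Lemma \ref{coef} we use, near a point $z$, matrices from $\mathbb S_{\nu_{k(z)}}$ and a neighborhood contained in $U_{k(z)}$. The glued matrix at any point $z'$ is a convex combination of matrices from those $\mathbb S_{\nu_k}$ for which $z'\in U_k$. So $A(z')\to I$ as $z'$ leaves the compact subsets of $U$, and the last assertion follows.
\end{proof}

\begin{cor}\label{harnack}
There is an equation {\rm(\ref{eqb})} in $\R^n\times(-\infty,0)$, with smooth coefficients satisfying {\rm(\ref{ell})} and {\rm(\ref{b})}, that has a bounded positive smooth solution such that
$$
\lim_{t\to0}u(x,t)=\pi\quad\mbox{for }x_1>0,\qquad\lim_{t\to0}u(x,t)=0\quad\mbox{for }x_1<0 .
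$$
Consequently, neither an interior modulus of continuity nor the Harnack constant can be estimated in terms of $n$, $\nu$ and the norm in {\rm(\ref{b})}. For $r=1$ the leading coefficients can be taken uniformly continuous.
\end{cor}

\begin{proof}
Apply Theorem \ref{smooth} with $u_0=\frac\pi2+\arctan\big(x_1/\sqrt{-t}\,\big)$ and $\omega=\min\{u_0/2,\,-t\}$.
\end{proof}

\subsection{It\^o equations}

Consider the equation
\begin{equation}\label{ito}
\xi_t=\int_0^t\sqrt{2A(\xi_s,s)}\,dW_s+\int_0^tb(\xi_s,s)\,e_1\,ds,\qquad0\le t\le T,
\end{equation}
where $W$ is an $n$-dimensional Wiener process. A weak solution is a continuous adapted process, on some filtered probability space carrying $W$, such that $\int_0^T|b(\xi_s,s)|\,ds<\infty$ and (\ref{ito}) holds almost surely.

Krylov \cite{Kr21} proved that a weak solution exists for every Borel $A$ with values in $\mathbb S_\nu$, provided that the stronger of the two mixed norms of the drift is finite for some $p,q$ with $n/p+1/q\le1$. This includes $b\in L_{n+1}$, so the next theorem cannot be extended to $r=n+1$. The idea of trapping the process at its starting point is used in \cite{Kr21} for $n/p+1/q>1$.

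\begin{thm}\label{sde}
There exist Borel functions $A:\R^{n+1}\to\mathbb S_\nu$ and $b$, smooth outside the hyperplane $x_1=0$, such that $b$ satisfies {\rm(\ref{b})} and equation {\rm(\ref{ito})} has no weak solution for any $T>0$. If $r=1$, then $A$ can be taken uniformly continuous.
\end{thm}

\begin{proof}
Apply Theorem \ref{smooth} with $U=\{x_1\ne0\}$, $u_0=x_1^4$ and $\omega=x_1^4/2$. Then reverse the time and change the sign of $b$. We obtain $A$, $b$ and a function $V$, smooth for $x_1\ne0$, such that
\begin{equation}\label{V}
\partial_tV+a^{ij}D_iD_jV+b\,D_1V=0,\qquad\tfrac12x_1^4\le V\le\tfrac32x_1^4\qquad(x_1\ne0).
\end{equation}
For $x_1=0$ we put $A=I$ and $b=0$.

Suppose that $\xi$ is a weak solution, and let $Y$ be its first coordinate. Put
$$
T_*=T\wedge\inf\Big\{t:\ \int_0^t|b(\xi_s,s)|\,ds\ge1\Big\}.
$$
Then $T_*>0$ almost surely. For $0<\delta<R$ we define $T_0=0$ and
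$$
S_k=\inf\{t\ge T_{k-1}:|Y_t|=\delta\},\qquad T_k=\inf\{t\ge S_k:|Y_t|=\delta/2\},
$$
with $\inf\emptyset=\infty$. On $[0,T_*]$ the martingale part of $Y$ has quadratic variation at most $2T/\nu$, and the drift part has total variation at most $1$. Therefore
$$
\frac{\delta^2}4\sum_k{\bf P}(S_k\le T_*)\le{\bf E}\sum_k\big|Y_{S_k\wedge T_*}-Y_{T_{k-1}\wedge T_*}\big|^2\le\frac{4T}\nu+2 .
$$

By (\ref{V}) and It\^o's formula, $V(\xi_t,t)$ is a nonnegative local martingale on $[S_k,T_k\wedge T_*]$. It starts from a value at most $\frac32\delta^4$, and it is at least $\frac12R^4$ when $|Y_t|=R$. By the maximal inequality, the probability that $S_k\le T_*$ and $|Y|$ reaches $R$ on this interval is at most $3(\delta/R)^4\,{\bf P}(S_k\le T_*)$. Outside these intervals $|Y|\le\delta$. Summing over $k$, we obtain
$$
{\bf P}\Big(\sup_{t\le T_*}|Y_t|\ge R\Big)\le C\delta^2R^{-4}.
$$
Letting $\delta\to0$ and then $R\to0$, we find that $Y=0$ on $[0,T_*]$. This is impossible, since the quadratic variation of $Y$ on this interval is at least $2\nu T_*>0$.
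\end{proof}

Two questions are not settled here. We do not claim that (\ref{fail}) is optimal for a fixed $\nu$. We also do not decide whether the quasilinear existence theorem of \cite{KN} holds in the weaker norm. Theorem \ref{main} and Corollary \ref{harnack} show that, for inner exponent less than $n+1$, it cannot be derived from maximum and H\"older estimates that use only the ellipticity of the leading coefficients.

\section{Appendix. Norms of oscillating functions}

\begin{lem}\label{app}
The three norms of Sect.~{\rm\ref{osc}} have properties {\rm(A)} and {\rm(B)}.
\end{lem}

\begin{proof}
Put $\Theta=|h|^{r_j}$ and $\overline\Theta=\int_0^1\Theta$.

Consider first the mixed norms. For any integrable $\Phi$,
\begin{equation}\label{fejer}
\int\Phi(y)\,\Theta(\lambda y_j)\,dy\to\overline\Theta\int\Phi(y)\,dy\qquad\mbox{as }\lambda\to\infty .
\end{equation}
If $z_j$ is a variable of the inner integral, we apply (\ref{fejer}) to that integral and then use dominated convergence. If $z_j$ is a variable of the outer integral, then $h(\lambda z_j)$ factors out of the inner one, and we apply (\ref{fejer}) to the outer integral. This proves (A). Property (B) follows from dominated convergence, since $\Sigma$ is a compact set of measure zero.

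Now consider the norm $[\,\cdot\,]_{r,\sigma}$. Along any straight line, the second derivative of $\varphi_{j,\lambda}$ with respect to arc length equals $2\lambda^{1/3}$. By the van der Corput lemma \cite[Ch.~VIII, \S1]{St},
$$
\Big|\int_\ell e^{2\pi ik\varphi_{j,\lambda}}\Big|\le C\lambda^{-1/6}
$$
for every segment $\ell$ and every integer $k\ne0$. Integration by parts gives the same rate when the integrand is multiplied by a fixed function from $C_0^1(\R^{n+1})$. We approximate $|P|^r$ uniformly by such functions and $\Theta$ uniformly by trigonometric polynomials. This gives
$$
\sup_{|\ell|\le1}\Big|\int_\ell|P|^r\,\Theta(\varphi_{j,\lambda})-\overline\Theta\int_\ell|P|^r\Big|\to0\qquad\mbox{as }\lambda\to\infty .
$$
We use this for segments with $|\ell|\ge\delta$, and the trivial bound for shorter ones. It follows that
$$
\limsup_{\lambda\to\infty}\,[P\,h(\varphi_{j,\lambda})]_{r,\sigma}\le
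\max\Big\{\overline\Theta^{\,1/r}[P]_{r,\sigma},\ \delta^\sigma\sup|P|\,\sup|h|\Big\}.
$$
Letting $\delta\to0$, we obtain (A).

Finally, every line meets the $\delta$-neighborhood $\Sigma_\delta$ of $\Sigma$ in a set of length at most $C\sqrt\delta$. Hence
$$
[\chi_{\Sigma_\delta}]_{r,\sigma}\le\sup_{0<s\le1}s^\sigma\min\big\{1,\,C\sqrt\delta/s\big\}^{1/r}\to0\qquad\mbox{as }\delta\to0,
$$
which gives (B).
\end{proof}

\end{document}
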